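\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\veps{\ensuremath{\varepsilon}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\leaf}{\operatorname{leaf}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title{Near-Optimal Lower Bounds for Text Indexing with Small Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast a text index can be if it occupies only $O(b)$ words more than the text. Sparse suffix trees and compressed suffix arrays spend these words on a sample of $b$ suffixes, and pay a factor of about $n/b$ at query time. Lower bounds that account for this factor have needed either a text stored verbatim or a query time of at most about $\log n$.

We remove both restrictions. Let $b\geq n^{1-1/2000}$. In the cell probe model, over any constant alphabet, an index that counts occurrences in polylogarithmic time needs $n/(b\polylog n)$ time to locate an occurrence, to extract a substring, or to return an entry of the suffix array or of its inverse. The FM-index attains this bound up to polylogarithmic factors. A structure that stores nothing but the suffix array needs $\sqrt{n/b}/\polylog n$ time. The proof rests on a property of random texts: almost no small modification preserves the number of occurrences of every short pattern.
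\end{abstract}

\section{Introduction}

In the small space indexing problem we are given a text $T$ of length $n$ over an alphabet of constant size $\sigma$, and we must represent it in $n\log\sigma+r$ bits so that searches are fast. The quantity $r$ is called the \emph{redundancy}. The standard way to keep it small is to index only $b$ of the suffixes. This is the idea behind the sparse suffix tree of K\"arkk\"ainen and Ukkonen~\cite{KU96}. Bille et al.~\cite{BGKSV12} showed that such a tree can be built in near-linear time within $O(b)$ words, and later work reached linear time with randomization~\cite{GK17,BGP20} and, for $b\geq n^{\Omega(1)}$, without it~\cite{KS24}. We ask what $O(b)$ words can achieve once the construction is over.

The best known general answer also uses a sample. The FM-index~\cite{FM05} and the compressed suffix array~\cite{GV05,GGV03} replace the text by a searchable encoding and can keep just $b$ evenly spaced suffixes. They count occurrences quickly, but to locate an occurrence or to read the text they walk up to $n/b$ steps to the nearest sample. There were good reasons to suspect that this walk could be avoided. Rank and select on bit vectors once had a similar tradeoff, until P\u{a}tra\c{s}cu~\cite{Pat08} made the redundancy fall exponentially with the query time. It follows from his result that counting alone takes polylogarithmic time with redundancy $n^{1-\Omega(1)}$. Prezza~\cite{Pre21} showed that access to the text and longest common prefix queries, the main tool of~\cite{BGKSV12}, need only $O(\log n)$ redundant bits.

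Earlier lower bounds leave room for such an improvement. Those of Demaine and L\'opez-Ortiz~\cite{DL03} and of G\'al and Miltersen~\cite{GM07} assume that the text is stored verbatim beside the index, so they do not apply to the FM-index. The closest result is due to Golynski~\cite{Gol09}, who allows arbitrary encodings and bounds the redundancy of supporting both search and retrieval. His method stops at roughly logarithmic query time. It has to, since it also applies to permutations, where the tradeoff breaks down at that point~\cite{MRRR12}. The bound for rank queries in~\cite{PV10} also vanishes there. For recent work on suffix array queries see~\cite{KK26,Tha26}. To our knowledge, no earlier result excluded a complete text index with $O(\log n)$ bits of redundancy and polylogarithmic query time.

\paragraph{Results}
We prove lower bounds in the cell probe model that place no restriction on the encoding and hold up to polynomial query times. Suppose that an index counts the occurrences of a pattern of length $O(\log n)$ with $t_c$ probes, and extracts a substring of length $O(\log n)$ with $t_a$ probes, where $t_a,t_c\leq n^{1/1000}$. We show in Theorem~\ref{thm:main} that
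\[
 r=\Omega\left(\frac{n}{t_c\,(t_a+t_c)\log^3 n}\right).
\]
This has two consequences. First, among indexes that count in polylogarithmic time, sampling is optimal up to polylogarithmic factors. With $O(b)$ redundant words, where $b\geq n^{1-1/2000}$, the best time for locating, extracting, suffix array queries and inverse suffix array queries is $n/b$ up to such factors (Theorem~\ref{thm:tight}). Second, a structure that supports only suffix array queries, or only inverse suffix array queries, in $t\leq n^{1/2000}$ probes has $r=\Omega(n/(t^2\log^5 n))$ (Theorem~\ref{thm:sa}). So polylogarithmic time requires redundancy $n/\polylog n$, and redundancy $n^{1-\Omega(1)}$ requires time $n^{\Omega(1)}$.

Like~\cite{GM07,Gol09}, we delete memory cells and recover the input from the queries that survive. The obstacle is that changing one letter affects only a few relevant queries, and all of them might probe the same cell. We overcome it with the counts of patterns slightly shorter than $\log_\sigma n$. There are so few of these patterns that most cells are never probed for any of them. Nevertheless, their counts detect almost every small change to a random text (Section~\ref{sec:rigid}). It follows that a typical cell can be bypassed with the help of a few other cells, and hence that many cells are redundant (Section~\ref{sec:delete}).

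\section{Preliminaries}

The alphabet $\Sigma$ has size $\sigma\geq2$. Hidden constants may depend on $\sigma$, and $n$ is sufficiently large. Logarithms are in base $2$ unless a base is shown. Until Section~\ref{sec:tradeoffs} texts are cyclic, and positions $0,\dots,n-1$ are taken modulo $n$. We write $T[i,m]$ for the substring of length $m$ that starts at position $i$, and call it an \emph{$m$-gram}. The \emph{count} of a string $P$ in $T$ is the number of positions $i$ with $T[i,|P|]=P$. The \emph{$\ell$-spectrum} of $T$ is the multiset of its $n$ $\ell$-grams. We fix $L=\lceil 3\log_\sigma n\rceil$ and call $W_i=T[i,L+1]$ the \emph{window} of $T$ at $i$.

\paragraph{Random Texts}
Regard a set of equations of the form ``the letters at $x$ and $y$ are equal'' as a graph on the positions. If this graph is a forest with $e$ edges, then a uniformly random text satisfies the equations with probability $\sigma^{-e}$. In particular,
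\begin{equation}\label{eq:match}
 \Pr\bigl[T[i,m]=T[i',m]\bigr]=\sigma^{-m}\qquad\text{for $i\neq i'$ and $m\leq n/2$.}
\end{equation}
Indeed, a cycle or a repeated edge would require $\{i,\dots,i+m-1\}$ to contain a whole coset of the subgroup of $\mathbb{Z}_n$ generated by $i'-i$, and this interval is too short. By~\eqref{eq:match}, the $L$-grams of a random text are distinct with probability at least $1-1/n$.

\paragraph{Cell Probes and Certificates}
A \emph{representation} of a family $\F\subseteq\Sigma^n$ assigns to each $T\in\F$ a memory of $S$ cells, each of $w=\Theta(\log n)$ bits. Its redundancy is $r=Sw-n\log\sigma$. A query is charged only for the cells that it probes. By merging neighboring cells we may assume that $w\geq 2\log n$. This adds $O(\log n)$ to $r$, which is negligible in all our bounds.

A set $C$ of cells \emph{certifies} a statement about $T$ if the statement is true of every $T'\in\F$ whose memory agrees with that of $T$ on $C$. The cells probed by a query certify its answer. We speak of a \emph{$(t_a,t_c)$-representation}, where $t_a,t_c\geq1$, if for every $T\in\F$
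\begin{itemize}
\item for each position $i$, some $t_a$ cells certify that the window at $i$ is $W_i$, and
\item for each string of length at most $L+1$, some $t_c$ cells certify its count.
\end{itemize}
We never require that certificates be easy to find.

\section{Texts with the Same Spectrum}\label{sec:rigid}

Viewing the texts with a given spectrum as Eulerian tours of a de Bruijn graph is classical, and so is the fact that a random text is determined by its $\ell$-spectrum only when $\ell$ is about $2\log_\sigma n$ or more~\cite{Ukk92,DFS94}. We work with $\ell$ below $\log_\sigma n$, where a great many texts share the spectrum. We show that, apart from a few exceptional places, none of them is close to $T$.

Throughout this section $\veps=1/500$, and $\ell$ is an integer such that $k=\ell-1$ satisfies
\begin{equation}\label{eq:ell}
 n^{1-\veps}\leq\sigma^k\leq n .
\end{equation}
We put $H=\lceil 2\ell n^\veps\rceil$.

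\subsection{Two Properties of Random Texts}

A \emph{match} is an ordered pair $(i,i')$ of distinct positions with $T[i,k]=T[i',k]$. It is \emph{short} if $i$ and $i'$ are at distance at most $3H$. A match that is not short is \emph{double} if there is a match $(i+s,i'+s')$ with $|s|,|s'|\leq H$ such that $s\neq s'$ or $|s|\geq k$. A position is \emph{exceptional} if it is within distance $H$ of the first component of a short or double match.

\begin{lemma}\label{lem:exceptional}
With probability $1-o(1)$, a random text has at most $\sqrt n$ exceptional positions.
\end{lemma}
\begin{proof}
By~\eqref{eq:match} and~\eqref{eq:ell}, the expected number of short matches is at most $6Hn\sigma^{-k}\leq 6Hn^\veps$.

Fix $i,i',s,s'$ as in the definition of a double match. The equations form two matchings of $k$ edges each, between an interval around $i$ and a disjoint interval around $i'$. If $s=s'$ and $|s|\geq k$, the matchings have no vertex in common. If $s\neq s'$, they have no edge in common, and a cycle would have to alternate between them. This is impossible, since every two steps shift the position by the same nonzero amount. In both cases we have a forest with $2k$ edges. The expected number of double matches is therefore at most $n^2(2H+1)^2\sigma^{-2k}=O(H^2n^{2\veps})$.

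So the expected number of exceptional positions is $O(H^3n^{2\veps})=n^{5\veps+o(1)}$, and Markov's inequality applies.
\end{proof}

A \emph{segment} is an interval of at most $H$ positions. Consider an ordered list of disjoint segments. An occurrence of a $k$-gram inside one segment is \emph{repeated} if the same string occurs inside an earlier segment of the list. A position is \emph{copied} if a repeated occurrence covers it.

\begin{lemma}\label{lem:sparse}
With probability $1-o(1)$, in a random text every list of $g$ disjoint segments, where $1\leq g\leq n^\veps$, has fewer than $\frac{21}{20}kg$ copied positions.
\end{lemma}
\begin{proof}
Suppose that a list has at least $\frac{21}{20}kg$ copied positions. Take an inclusion-minimal set of repeated occurrences that covers at least this many positions. By minimality it covers fewer than $\frac{21}{20}kg+k$ positions, and covers each at most twice. So it has at most $5g$ members.

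A witness consists of the list, these occurrences, and an earlier occurrence for each of them. There are at most $(nH)^g\bigl((gH)^2+1\bigr)^{5g}\leq n^{(1+21\veps+o(1))g}$ possible witnesses. In a fixed witness, every covered position is required to equal a position of an earlier segment. Keeping one such equation per covered position gives a forest. Hence the witness is valid with probability at most $\sigma^{-1.05kg}\leq n^{-1.05(1-\veps)g}$. The total failure probability is at most
\[
 \sum_{g\geq1} n^{(-0.05+22.05\veps+o(1))g}=o(1). \qedhere
\]
\end{proof}

\subsection{Small Modifications}

Let $T$ satisfy the conclusions of both lemmas. Suppose that a text $T'\neq T$ has the same $\ell$-spectrum and differs from $T$ in at most $n^\veps$ positions, none of them exceptional. We derive a contradiction by exhibiting a list with too many copied positions.

Split the differing positions into \emph{clusters}, starting a new cluster whenever two consecutive ones are more than $2\ell$ apart. Let $g\leq n^\veps$ be the number of clusters. To a cluster $X$ with first position $p$ and last position $q$ we attach the segment $[p-k,q+k]$. These segments are disjoint and have length at most $H$.

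The de Bruijn graph has vertex set $\Sigma^k$, and each string in $\Sigma^\ell$ is an edge from its prefix to its suffix. On the segment of $X$, the texts $T$ and $T'$ spell two walks $\pi_X$ and $\pi'_X$ in this graph. Both go from $u_X=T[p-k,k]$ to $v_X=T[q+1,k]$. Their first edges differ, and so do their last edges. Every $\ell$-gram containing a differing position lies inside one of the segments. Since the spectra are equal, we get:
\begin{equation}\label{eq:edges}
 \text{the walks $\pi'_X$ together use the same multiset of edges as the walks $\pi_X$.}
\end{equation}

Call two distinct clusters $X$ and $Y$ \emph{neighbors} if $\pi_X$ and $\pi_Y$ share a vertex. The \emph{degree} of a cluster is its number of neighbors. For each $X$, use~\eqref{eq:edges} to choose a cluster $Y$ such that $\pi_Y$ contains the first edge of $\pi'_X$, and call it the \emph{left partner} of $X$. The \emph{right partner} is chosen in the same way for the last edge of $\pi'_X$.

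\begin{lemma}\label{lem:partners}
Each $\pi_X$ is a simple path. The path of the left partner of $X$ meets $\pi_X$ only in $u_X$, and the path of the right partner meets it only in $v_X$. In particular, the partners are two different neighbors of $X$.
\end{lemma}
\begin{proof}
The whole segment of $X$ is within distance $H$ of its position $p$, which is not exceptional. So no short or double match has its first component in the segment. A repeated vertex of $\pi_X$ would be a short match, and therefore $\pi_X$ is simple. In particular $u_X\neq v_X$.

Suppose that $\pi_X$ and $\pi_Y$ share two vertices, where $Y\neq X$. These give matches $(i,i')$ and $(i+s,i'+s')$ with $|s|,|s'|\leq H$. As $(i,i')$ is neither short nor double, $s=s'$ and $|s|<k$. The two matches thus overlap and form one common substring. Hence $\pi_X$ and $\pi_Y$ share the entire subpath between the two vertices.

Now let $Y$ be the left partner of $X$. The path $\pi_Y$ leaves $u_X$ by an edge other than the first edge of $\pi_X$, so $Y\neq X$. If the paths shared a second vertex, $\pi_Y$ would also contain the first edge of $\pi_X$. It would then leave $u_X$ twice, although it is simple. The argument for the right partner is symmetric.
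\end{proof}

\begin{lemma}\label{lem:degree}
Every cluster of degree $2$ has a partner of degree at least $3$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:partners}, the path of a cluster of degree $2$ meets other paths only in its endpoints. Suppose that $Y$, its left partner $X$ and its right partner $Z$ all have degree $2$.

The vertex $u_Y$ lies only on $\pi_Y$ and $\pi_X$. It is an endpoint of $\pi_X$, and $\pi_X$ has an edge leaving it, so $u_X=u_Y$. Consequently no edge in~\eqref{eq:edges} enters $u_Y$. By symmetry, no edge in~\eqref{eq:edges} leaves $v_Y$.

Some walk $\pi'_V$ uses the first edge of $\pi_Y$. Since no edge enters $u_Y$, the walk begins with this edge. Then $u_V=u_Y$, so $V\in\{X,Y\}$. The first edges of $\pi'_Y$ and $\pi_Y$ differ, so $V=X$. The interior vertices of $\pi_Y$ lie on no other path. At such a vertex $\pi'_X$ can neither stop nor leave $\pi_Y$. It therefore reaches $v_Y$, where it must stop. This gives $v_X=v_Y$, whereas $\pi_X$ meets $\pi_Y$ only in $u_Y$.
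\end{proof}

We now order the segments in two ways. Let $x$ be the fraction of the clusters that have degree $2$. Note that $u_X$ and $v_X$ occupy disjoint parts of the segment of $X$.

First, use a uniformly random order. Each of the $2k$ positions of $u_X$ and $v_X$ is copied with probability at least $1/2$, because of the corresponding partner. If $X$ has a third neighbor, consider the $k$ positions of a $k$-gram shared with it. Those outside $u_X$ and $v_X$ are copied with probability at least $1/2$. Those inside are covered by $k$-grams shared with two different neighbors, so their probability is at least $2/3$. Either way each adds at least $1/6$. The expected number of copied positions is thus at least $\bigl(x+\frac76(1-x)\bigr)kg$.

Second, put the clusters of degree at least $3$ first, followed by the others in random order. By Lemma~\ref{lem:degree}, a cluster of degree $2$ always comes after one of its partners, and it comes after the other with probability at least $1/2$. The expected number of copied positions is at least $\frac32xkg$.

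Since $\frac9{10}\bigl(x+\frac76(1-x)\bigr)+\frac1{10}\cdot\frac32x=\frac{21}{20}$, some order has at least $\frac{21}{20}kg$ copied positions. This contradicts Lemma~\ref{lem:sparse} and proves the result of this section.

\begin{theorem}\label{thm:rigid}
Let $\ell$ satisfy~\eqref{eq:ell}. With probability $1-o(1)$, a random text $T$ has at most $\sqrt n$ exceptional positions and the following property. If a text has the same $\ell$-spectrum as $T$, and differs from $T$ only within a set of at most $n^\veps$ positions that are not exceptional, then it is equal to $T$.
\end{theorem}

\section{Deleting Cells from an Index}\label{sec:delete}

Fix a $(t_a,t_c)$-representation of a family $\F$ with $|\F|\geq\sigma^n/2$, where $t_a,t_c\leq n^{1/1000}$. We may assume that $r\leq n$. Since the memory determines the text, $S=\Theta(n/\log n)$. Let $\ell$ be the largest integer with
\begin{equation}\label{eq:choice}
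 \sigma^\ell\, t_c\leq S/10 .
\end{equation}
Then~\eqref{eq:ell} holds and $\ell\leq L$. Call $T\in\F$ \emph{typical} if its $L$-grams are distinct and it satisfies the conclusion of Theorem~\ref{thm:rigid}. At least $\sigma^n/3$ texts are typical.

Fix a typical $T$. Choose a certificate $A_i$ of at most $t_a$ cells for each window $W_i$, and a certificate $C_x$ of at most $t_c$ cells for the count of each string $x$ of length at most $L+1$. The argument has two stages. We first show that most cells can be bypassed individually, and then delete many cells at once.

\paragraph{The Trie}
Call a string \emph{inner} if it is shorter than $\ell$, or if it has length at most $L$ and occurs in $T$. Consider the trie whose nodes are the empty string and all one-letter extensions of inner strings. It has $O(n\log n)$ nodes. Its leaves are the nodes that are not inner, and their lengths lie between $\ell$ and $L+1$. The leaves that occur in $T$ are exactly the windows $W_i$, and each has count $1$. For any text $T'$ and position $j$, exactly one leaf is a prefix of $T'[j,L+1]$. We denote it by $\leaf_{T'}(j)$.

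For a leaf $x$, let $x^-$ be $x$ without its first letter. Removing the first letter of a nonempty inner string leaves an inner string, so $x^-$ is a node. The \emph{successors} of $x$ are the leaves that have $x^-$ as a prefix. We use three facts.
\begin{enumerate}
\item[(S1)] For any text $T'$, $\leaf_{T'}(j+1)$ is a successor of $\leaf_{T'}(j)$.
\item[(S2)] A leaf $y$ is a successor of at most $\sigma$ leaves. Indeed, each of them is a prefix of $ay$ for some letter $a$.
\item[(S3)] $W_i$ has $\sigma$ successors, and $W_{i+1}$ is the only one that occurs in $T$. This holds because the $L$-grams of $T$ are distinct.
\end{enumerate}

\subsection{Stage 1: Bypassing One Cell}

A cell $c$ \emph{blocks} a position $i$ if $c\in A_i$, and it \emph{blocks} a node $x$ if $c\in C_x$. Let $I_c$ be the set of positions $i$ such that
\begin{enumerate}
\item[(I1)] $c$ blocks $W_i$ or one of its siblings in the trie, or
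\item[(I2)] $W_i$ is a successor of a leaf blocked by $c$.
\end{enumerate}

Consider four quantities for each cell. The table bounds their sums over all cells, using (S2) in the last two rows, and hence their averages.
\begin{center}
\begin{tabular}{lll}
quantity & sum & average\\ \hline
blocked positions & $nt_a$ & $O(t_a\log n)$\\
blocked nodes & $O(t_cn\log n)$ & $O(t_c\log^2n)$\\
successors of blocked leaves & $O(t_cn\log n)$ & $O(t_c\log^2n)$\\
$|I_c|$ & $2\sigma nt_c$ & $O(t_c\log n)$
\end{tabular}
\end{center}
A cell is \emph{good} if each of these quantities is at most ten times its average, and the cell blocks no string of length $\ell$, no exceptional position, and not position $0$. The first condition excludes at most $4S/10$ cells. By~\eqref{eq:choice}, the second excludes at most $S/10+(\sqrt n+1)t_a$. So at least $S/3$ cells are good.

For a good cell $c$ we now build a set $N(c)$ of other cells that certifies the windows at all positions of $I_c$. Below, ``blocked'' means blocked by $c$.

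\paragraph{The Replacement Certificate}
Split the blocked positions into maximal intervals. Let $Z$ be the union of those intervals that meet $I_c$. Let $J$ consist of $I_c\setminus Z$ and of the positions immediately before and after each interval of $Z$. No position of $J$ is blocked, and $|J|\leq3|I_c|$.

Let $\Lambda$ consist of the blocked leaves and the windows $W_i$ with $i\in Z$. Let $\Gamma$ be the set of all prefixes of blocked nodes and of members of $\Lambda$. The leaves that belong to $\Gamma$ are exactly those of $\Lambda$. Let $Q$ be the set of \emph{unblocked} nodes that are
\begin{enumerate}
\item[(Q1)] successors of a leaf in $\Lambda$, or of a window $W_i$ with $i\in J$, or
\item[(Q2)] children of a node in $\Gamma$.
\end{enumerate}
Define
\[
 N(c)=\bigcup_{i\in J}A_i\ \cup\ \bigcup_{x\in Q}C_x .
\]
By construction $c\notin N(c)$. Since $c$ is good, $|J|=O(t_c\log n)$ and $|\Gamma|=O((t_a+t_c)\log^3n)$. Together with (S3) this also gives $|Q|=O((t_a+t_c)\log^3n)$. Hence $|N(c)|\leq M$ for a value
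\[
 M=O\bigl(t_c\,(t_a+t_c)\log^3n\bigr)
\]
that depends on neither $T$ nor $c$.

Let $T'\in\F$ be any text whose memory agrees with that of $T$ on $N(c)$. Then $T'$ has the window $W_i$ at every $i\in J$, and every node of $Q$ has the same count in $T'$ as in $T$. Lemma~\ref{lem:confined} confines the content of $T'$ on $Z$. Lemma~\ref{lem:balance} shows that this content has the correct $\ell$-grams, and Lemma~\ref{lem:repair} concludes that it is correct.

\begin{lemma}\label{lem:confined}
For every $j\in Z$, $\leaf_{T'}(j)\in\Lambda$.
\end{lemma}
\begin{proof}
We use induction along an interval $[e,f]$ of $Z$. Let $j\in[e,f]$, $x=\leaf_{T'}(j-1)$ and $y=\leaf_{T'}(j)$. If $j=e$ then $x=W_{e-1}$, because $e-1\in J$. Otherwise $x\in\Lambda$ by induction. By (S1), $y$ is a successor of $x$.

Suppose that $y\notin\Lambda$. Then $y$ is unblocked, so $y\in Q$ by (Q1). It occurs in $T'$ and hence in $T$. Thus $y=W_i$ for some $i\notin Z$, and its count in both texts is $1$.

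We claim that $i\in J$. If $x$ is blocked, then $i\in I_c\setminus Z$ by (I2). Otherwise $x=W_h$, where $h\in Z$ or $h=e-1$, and (S3) gives $i=h+1$. As $i\notin Z$, the position $h$ must end an interval of $Z$, and again $i\in J$.

So $y$ occurs in $T'$ both at $i\notin Z$ and at $j\in Z$. This contradicts its count.
\end{proof}

\begin{lemma}\label{lem:balance}
The multisets $\{T'[j,\ell]:j\in Z\}$ and $\{T[j,\ell]:j\in Z\}$ are equal.
\end{lemma}
\begin{proof}
Both have $|Z|$ members. It is therefore enough to show that no $P\in\Sigma^\ell$ appears more often in the first than in the second. If $P\notin\Gamma$, then by Lemma~\ref{lem:confined} it does not appear in the first at all.

Let $P\in\Gamma$, and let $\Lambda_P$ be the set of leaves of $\Lambda$ below $P$. Since $c$ is good, $P$ is unblocked, so $P\in Q$ by (Q2). The leaves below $P$ that are not in $\Lambda_P$ are partitioned among the subtrees of the nodes $x\notin\Gamma$ that extend $P$ and have their parent in $\Gamma$. These nodes are unblocked and belong to $Q$. In any text, the number of positions whose leaf lies in $\Lambda_P$ is the count of $P$ minus the counts of these nodes. So this number is the same in $T$ and $T'$.

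In $T$, such positions are of two kinds: the $i\in Z$ with $T[i,\ell]=P$, and the $i\notin Z$ for which $W_i$ is a blocked leaf below $P$. By (I1), the positions of the second kind lie in $J$, so they have the same leaves in $T'$. The number of remaining positions of $T'$ with a leaf in $\Lambda_P$ thus equals the number of positions of the first kind. By Lemma~\ref{lem:confined}, these remaining positions include every $j\in Z$ with $T'[j,\ell]=P$.
\end{proof}

\begin{lemma}\label{lem:repair}
For every $i\in I_c$, the window of $T'$ at $i$ is $W_i$.
\end{lemma}
\begin{proof}
For each interval $[e,f]$ of $Z$ we have $e-1,f+1\in J$. So $T$ and $T'$ agree on the $L$ positions starting at $e$, and on the $L$ positions starting at $f+1$.

Let $U$ be the text that equals $T'$ on $Z$ and $T$ elsewhere. An $\ell$-gram that starts in $[e,f]$ ends at most $\ell\leq L$ positions after $f$. Hence $U[j,\ell]=T'[j,\ell]$ for $j\in Z$. An $\ell$-gram that starts outside $Z$ meets an interval of $Z$ only within its first $\ell$ positions. Hence $U[j,\ell]=T[j,\ell]$ for $j\notin Z$. By Lemma~\ref{lem:balance}, $U$ and $T$ have the same $\ell$-spectrum.

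They differ only within $Z$. Since $c$ is good, $Z$ has $O(t_a\log n)\leq n^\veps$ positions, none of them exceptional. Theorem~\ref{thm:rigid} gives $U=T$. So $T'$ agrees with $T$ on each interval of $Z$ and on the $L$ positions after it, and therefore has the correct window at every position of $Z$. The other positions of $I_c$ belong to $J$.
\end{proof}

\subsection{Stage 2: Deleting Many Cells}

The remaining step resembles the redundancy bound for locally repairable codes~\cite{GHSY12}. Join two good cells $c$ and $c'$ by an edge if $c'\in N(c)$ or $c\in N(c')$. This graph has at least $S/3$ vertices and average degree at most $2M$. By Tur\'an's theorem it has an independent set $D$ of size
\[
 d=\left\lfloor\frac{S}{3(2M+1)}\right\rfloor .
\]
Then $N(c)$ is disjoint from $D$ for every $c\in D$.

\begin{lemma}\label{lem:determined}
If the memory of $T'\in\F$ agrees with that of $T$ outside $D$, then $T'=T$.
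\end{lemma}
\begin{proof}
We show by induction on $i$ that the window of $T'$ at $i$ is $W_i$. This holds for $i=0$, since $A_0$ contains no good cell. Suppose that it holds for $i-1$. The window $y$ of $T'$ at $i$ then starts with $T[i,L]$, so it is $W_i$ or a sibling of $W_i$. A sibling has count $0$ in $T$. If $y$ were a sibling, its counts in $T$ and $T'$ would differ, so $C_y$ would contain a cell $c\in D$. Then $i\in I_c$ by (I1). The memories agree on $N(c)$, so Lemma~\ref{lem:repair} gives $y=W_i$, a contradiction.
\end{proof}

Every typical text is thus specified by $d$ cell addresses and the contents of the other $S-d$ cells. Counting gives
\[
 \sigma^n/3\ \leq\ S^d\,2^{(S-d)w}\ =\ \sigma^n\,2^{\,r-d(w-\log S)} .
\]
Since $\log S\leq\log n\leq w/2$, we get $r\geq dw/2-2=\Omega(n/M)$. This is our main theorem.

\begin{theorem}\label{thm:main}
Let $\F\subseteq\Sigma^n$ contain at least half of all texts, and let $t_a,t_c\leq n^{1/1000}$. Every $(t_a,t_c)$-representation of $\F$ has redundancy
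\[
 r=\Omega\left(\frac{n}{t_c\,(t_a+t_c)\log^3n}\right).
\]
\end{theorem}

\section{Time-Space Tradeoffs for Text Indexes}\label{sec:tradeoffs}

We now return to ordinary, non-cyclic texts, and consider the following queries. Patterns have length at most $L+1$; this restriction only strengthens the lower bounds.
\begin{itemize}
\item $\textit{count}(P)$ returns the number of occurrences of $P$.
\item $\textit{locate}(P)$ returns the position of one occurrence of $P$, if there is any.
\item $\textit{extract}(i)$ returns the $L+1$ letters starting at position $i$.
\item $\textit{SA}(\rho)$ returns the position of the suffix of lexicographic rank $\rho$.
\item $\textit{ISA}(i)$ returns the rank of the suffix at position $i$.
\end{itemize}
Given a data structure for all texts of length $n$, we restrict it to the family $\F$ of texts whose cyclic $L$-grams are distinct. This family contains more than half of all texts. We also append a \emph{header} of $O(1)$ cells, which holds the first and last $L+1$ letters and the frequency of every letter.

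\begin{lemma}\label{lem:reduce}
Suppose that a query takes at most $t\geq1$ probes. If it is count, we may take $t_c=O(t)$. If it is extract or locate, we may take $t_a=O(t)$. If it is SA or ISA, we may take both $t_a=O(t\log n)$ and $t_c=O(t\log n)$.
\end{lemma}
\begin{proof}
The header determines all windows and all occurrences that wrap around the end of the text. This settles \textit{count} and \textit{extract}. For $T\in\F$, a window $W_i$ that does not wrap around occurs only at $i$. So $\textit{locate}(W_i)$ returns $i$, and the cells that it probes certify the window.

Suppose that the suffix at $i$ has rank $\rho$. This is certified by the cells probed by $\textit{SA}(\rho)$, and also by those probed by $\textit{ISA}(i)$. The rank and the letter frequencies determine the letter at $i$. Hence $O(t\log n)$ cells certify a window.

Given $P$, let $\rho$ suffixes be lexicographically smaller than $P$. Certify the positions of the suffixes of ranks $\rho-1$ and $\rho$, where these exist, and their first $|P|$ letters. In any text with these properties, exactly $\rho$ suffixes are smaller than $P$. The number of suffixes that are smaller than $P$ or begin with $P$ is certified in the same way. The difference is the number of occurrences of $P$, and we used $O(t\log n)$ cells.
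\end{proof}

The suffix array and the letter frequencies determine the text. So $n\log\sigma$ is, up to $O(\log n)$ bits, also the information-theoretic minimum for storing the suffix array alone. Substituting the last part of Lemma~\ref{lem:reduce} into Theorem~\ref{thm:main} bounds the space needed beyond this minimum.

\begin{theorem}\label{thm:sa}
A data structure of $n\log\sigma+r$ bits that answers SA queries, or ISA queries, with $t\leq n^{1/2000}$ probes has $r=\Omega\bigl(n/(t^2\log^5n)\bigr)$.
\end{theorem}

When counting is fast, the lower bound meets the known upper bound, which we recall. By~\cite{Pat08}, a bit vector of length $m\leq n$ with $h$ ones can be stored in $\log\binom mh+O(n^{3/4}\polylog n)$ bits with rank and select in $O(\log n)$ time. Use this for the $O(1)$ bit vectors of a wavelet tree~\cite{GGV03} of the Burrows-Wheeler transform, which then takes at most $n\log\sigma+O(n^{3/4}\polylog n)$ bits. Store the positions and ranks of $b$ evenly spaced suffixes, and mark these ranks in one more such bit vector. The result is an FM-index~\cite{FM05} with $O(b)$ redundant words for every $b\geq n^{4/5}$. It answers \textit{count} in $O(\log^2n)$ time and the other four queries in $O((n/b+\log n)\log n)$ time.

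Conversely, let $b\geq n^{1-1/2000}$. Suppose that an index with $r=O(b\log n)$ answers \textit{count} with $\polylog n$ probes and one of the other queries with $t$ probes. If $t\geq n^{1/2000}$, then $t\geq n/b$. Otherwise Lemma~\ref{lem:reduce} and Theorem~\ref{thm:main} apply with $t_c=\polylog n$ and $t_a=O(t\log n)$, and give $b\geq n/(t\polylog n)$. The two bounds combine as follows.

\begin{theorem}\label{thm:tight}
Let $n^{1-1/2000}\leq b\leq n$. Consider indexes that use $n\log\sigma+O(b\log n)$ bits and answer count in polylogarithmic time. For each of locate, extract, SA and ISA, every such index needs $\Omega\bigl(n/(b\polylog n)\bigr)$ probes in the worst case. One such index answers all four queries in $O((n/b)\polylog n)$ time.
\end{theorem}

We have not tried to optimize the constants in the exponents that limit $t$ and $b$. For a structure that stores only the suffix array, a gap remains between the lower bound $\sqrt{n/b}$ and the upper bound $n/b$, both up to polylogarithmic factors. Our argument also depends on exact counts, and so it does not cover an index that can only extract substrings and test whether a pattern occurs.

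{\small
\begin{thebibliography}{BGKSV12}

\bibitem[BGKSV12]{BGKSV12}
P.~Bille, I.~L. G{\o}rtz, T.~Kopelowitz, B.~Sach, and H.~W. Vildh{\o}j.
\newblock Sparse suffix tree construction with small space.
\newblock arXiv:1207.1135, 2012.

\bibitem[BGP20]{BGP20}
O.~Birenzwige, S.~Golan, and E.~Porat.
\newblock Locally consistent parsing for text indexing in small space.
\newblock In {\em SODA}, 2020.

\bibitem[DFS94]{DFS94}
M.~Dyer, A.~Frieze, and S.~Suen.
\newblock The probability of unique solutions of sequencing by hybridization.
\newblock {\em Journal of Computational Biology}, 1(2), 1994.

\bibitem[DL03]{DL03}
E.~D. Demaine and A.~L\'opez-Ortiz.
\newblock A linear lower bound on index size for text retrieval.
\newblock {\em Journal of Algorithms}, 48(1), 2003.

\bibitem[FM05]{FM05}
P.~Ferragina and G.~Manzini.
\newblock Indexing compressed text.
\newblock {\em Journal of the ACM}, 52(4), 2005.

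\bibitem[GGV03]{GGV03}
R.~Grossi, A.~Gupta, and J.~S. Vitter.
\newblock High-order entropy-compressed text indexes.
\newblock In {\em SODA}, 2003.

\bibitem[GHSY12]{GHSY12}
P.~Gopalan, C.~Huang, H.~Simitci, and S.~Yekhanin.
\newblock On the locality of codeword symbols.
\newblock {\em IEEE Transactions on Information Theory}, 58(11), 2012.

\bibitem[GK17]{GK17}
P.~Gawrychowski and T.~Kociumaka.
\newblock Sparse suffix tree construction in optimal time and space.
\newblock In {\em SODA}, 2017.

\bibitem[GM07]{GM07}
A.~G\'al and P.~B. Miltersen.
\newblock The cell probe complexity of succinct data structures.
\newblock {\em Theoretical Computer Science}, 379(3), 2007.

\bibitem[Gol09]{Gol09}
A.~Golynski.
\newblock Cell probe lower bounds for succinct data structures.
\newblock In {\em SODA}, 2009.

\bibitem[GV05]{GV05}
R.~Grossi and J.~S. Vitter.
\newblock Compressed suffix arrays and suffix trees with applications to text indexing and string matching.
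\newblock {\em SIAM Journal on Computing}, 35(2), 2005.

\bibitem[KK26]{KK26}
D.~Kempa and T.~Kociumaka.
\newblock Cell-probe lower bounds and complexity-preserving reductions for suffix array queries.
\newblock arXiv:2608.19172, 2026.

\bibitem[KS24]{KS24}
D.~Kosolobov and N.~Sivukhin.
\newblock Construction of sparse suffix trees and {LCE} indexes in optimal time and space.
\newblock In {\em CPM}, 2024.

\bibitem[KU96]{KU96}
J.~K\"arkk\"ainen and E.~Ukkonen.
\newblock Sparse suffix trees.
\newblock In {\em COCOON}, 1996.

\bibitem[MRRR12]{MRRR12}
J.~I. Munro, R.~Raman, V.~Raman, and S.~S. Rao.
\newblock Succinct representations of permutations and functions.
\newblock {\em Theoretical Computer Science}, 438, 2012.

\bibitem[Pat08]{Pat08}
M.~P\u{a}tra\c{s}cu.
\newblock Succincter.
\newblock In {\em FOCS}, 2008.

\bibitem[Pre21]{Pre21}
N.~Prezza.
\newblock Optimal substring equality queries with applications to sparse text indexing.
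\newblock {\em ACM Transactions on Algorithms}, 17(1), 2021.

\bibitem[PV10]{PV10}
M.~P\u{a}tra\c{s}cu and E.~Viola.
\newblock Cell-probe lower bounds for succinct partial sums.
\newblock In {\em SODA}, 2010.

\bibitem[Tha26]{Tha26}
S.~V. Thankachan.
\newblock Tiny suffix arrays.
\newblock arXiv:2610.35543, 2026.

\bibitem[Ukk92]{Ukk92}
E.~Ukkonen.
\newblock Approximate string-matching with $q$-grams and maximal matches.
\newblock {\em Theoretical Computer Science}, 92(1), 1992.

\end{thebibliography}
}

\end{document}
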